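\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\I{\mathbb I}
\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\ee{\mathrm e}
\newcommand\A{\mathsf A}
\newcommand\Gap{\operatorname{Gap}}
\newcommand\dist{\operatorname{dist}}
\newcommand\br[1]{\langle #1\rangle}

\begin{document}
\title{A polylogarithmic gap for greedy two-choice allocation on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Balanced allocations, Markov chains, coupling, concentration of measure}
\subjclass[2020]{60K35, 60C05, 68W20}

\begin{abstract}
Balls arrive at uniformly random edges of a graph, and each joins the less loaded endpoint. We prove that, on the $n$-vertex torus of any fixed dimension $d\ge3$, the largest and smallest loads differ by at most a power of $\log n$ with high probability, whatever the number of balls. This confirms a prediction for grids, due to Peres and recorded by Bansal and Feldheim. The bound available before was $O(n^{1/d}\log n)$. We couple two copies of the process level by level. The coupling gives concentration of measure for averages over boxes, and also an energy identity which ties individual loads to those averages.
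\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

We show that greedy two-choice allocation keeps the loads on a torus of dimension at least three within a polylogarithmic distance of each other. The method is to couple two copies of a Markov chain, deduce concentration of measure, and then calculate with expectations. We begin with the model and the results.

Fix $d\ge3$. For $L\ge3$, consider the nearest-neighbour graph on $V=\Z_L^d$, with $n=L^d$ vertices and $dn$ edges. Every vertex starts with load $0$. At each step an edge is chosen uniformly at random and a ball is added to its less loaded endpoint, a fair coin deciding ties. Let $X_N$ be the load vector after $N$ steps, and let $\Gap(X_N)$ be its largest entry minus its smallest.

\begin{theorem}\label{thm.main}
For each $d\ge3$ there are constants $C_d$ and $L_d$ such that, for all $L\ge L_d$ and all $N\ge0$,
\[
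\P\big(\Gap(X_N)>(\log n)^{C_d}\big)\le \ee^{-\log^2n}.
\]
\end{theorem}

There is a counterpart on the infinite lattice.

\begin{theorem}\label{thm.lattice}
Let $d\ge3$. Run the same rule on $\Z^d$ from zero loads, with balls arriving at each edge as a Poisson process of rate $1/d$. There is a constant $C'_d$ such that, for all large $t$, the load at the origin at time $t$ is within $(\log t)^{C'_d}$ of $t$ with probability at least $1-\ee^{-\log^2t}$.
\end{theorem}

On the complete graph, this is the two-choice process analysed by Azar, Broder, Karlin and Upfal~\cite{abku} and, for arbitrarily many balls, by Berenbrink, Czumaj, Steger and V\"ocking~\cite{bcsv}. Kenthapadi and Panigrahy~\cite{kp} introduced the version on graphs. Peres, Talwar and Wieder~\cite{ptw} bounded the gap on a regular graph by $O(\log n)$ divided by the normalised edge expansion. On the torus this is $O(L\log n)$, and we know of no earlier bound of order $o(L)$ for the greedy rule in any fixed dimension.

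Peres suggested that the greedy gap should agree, up to a factor $\log n$, with that of the Gaussian free field on the graph. Bansal and Feldheim~\cite[Section~1]{bf} record this suggestion, together with the resulting prediction that the gap is polylogarithmic on high-dimensional grids. Theorem~\ref{thm.main} proves that prediction for tori of every dimension $d\ge3$. The gap is $\Omega(\log n)$ with constant probability once $N$ is large~\cite{bf}, so the theorem is sharp apart from the value of $C_d$. Our $C_d$ is large, and we do not obtain the exponent that the free field suggests.

Polylogarithmic gaps on tori were known for other processes. Bansal and Feldheim~\cite{bf} achieve them with a non-local rule that compares the average loads of large sets; see Okechukwu~\cite{o2} for sharper bounds. The process in which the endpoints of the chosen edge average their loads is linear, and is studied in~\cite{ans,bhhkr,kr}. For the greedy rule some restriction on $d$ is necessary, since the gap on the cycle is $\Omega(\sqrt n)$~\cite{o1}.

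Our starting point is Luczak's analysis of a routing model~\cite{luczak}. There a coupling, measured in two distances, shows that most of the randomness has little influence on a local statistic. The Doob martingale then gives concentration about the mean, and the mean is found separately. We apply this scheme to averages over boxes. The additional work lies in finding a suitable coupling and in passing from boxes to single vertices. For the latter we use an exponential potential as in~\cite{ptw}, and adapt several classical devices: convex entropies for the difference of two solutions~\cite{kruzhkov}, Caccioppoli's inequality, exponential weights~\cite{davies}, and multi-scale arguments from percolation.

Section~\ref{S:conc} contains the concentration inequality. Section~\ref{S:chain} recasts the process as a chain indexed by load level, and outlines the proof. Section~\ref{S:couple} studies the coupling. Section~\ref{S:model} applies the concentration inequality, and Section~\ref{S:pot} estimates the potential. The theorems are proved in Section~\ref{S:proofs}. Sections~\ref{S:init} and~\ref{S:ext} discuss other initial conditions and open questions. One lemma is proved in an appendix.

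Throughout, $c$ and $C$ are positive constants depending only on $d$, which may change from line to line. Both $\|\cdot\|$ and $\dist$ refer to the supremum norm. For $\ell\le L$, a \emph{box of side $\ell$} is a set $Q_\ell(z)=z+\{0,\dots,\ell-1\}^d$.

\section{A concentration inequality}\label{S:conc}

The following is an analogue of the inequalities in~\cite[Section~2]{luczak}. Let $Z_{j+1}=\cF(Z_j,\xi(j))$, where $Z_0$ is fixed and all entries of the vectors $\xi(j)\in(0,\infty)^n$ are independent exponential variables of mean~$1$. For a real function $F$ of the state, put $P^iF(z)=\E[F(Z_i)\mid Z_0=z]$, assumed finite.

\begin{lemma}\label{lem.conc}
Suppose that, for all $i$ and $z$, the function $h(\xi)=(P^iF)(\cF(z,\xi))$ is non-decreasing in each entry. Suppose also that it grows by at most $\alpha s$ when one entry is raised by $s$, and by at most $\alpha's$ when all entries are raised by $s$. If $\vartheta^2\alpha\alpha'\le1/2$, then
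\[
\E\exp\big(\vartheta(F(Z_j)-\E F(Z_j))\big)\le\exp(4\vartheta^2\alpha\alpha'j).
\]
\end{lemma}

\begin{proof}
The function $h$ is Lipschitz. Almost everywhere, its partial derivatives lie in $[0,\alpha]$ and sum to at most $\alpha'$, so $|\nabla h|_2^2\le\alpha\alpha'$. The product exponential measure satisfies the Poincar\'e inequality $\operatorname{Var}g\le4\E|\nabla g|_2^2$; see~\cite{bl}. Following~\cite{as}, take $g=\ee^{\vartheta h/2}$. For $\varphi(\vartheta)=\E\ee^{\vartheta(h-\E h)}$, which is finite, this gives
\[
\varphi(\vartheta)\le(1-\vartheta^2\alpha\alpha')^{-1}\varphi(\vartheta/2)^2\le\ee^{2\vartheta^2\alpha\alpha'}\varphi(\vartheta/2)^2.
\]
Iteration yields $\varphi(\vartheta)\le\ee^{4\vartheta^2\alpha\alpha'}$. Given the past, each increment of the martingale $(P^{j-i}F(Z_i))_{0\le i\le j}$ has the form $h-\E h$, and the lemma follows.
\end{proof}

\section{The Markov chain of passage times}\label{S:chain}

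Let balls arrive at each edge at rate $1/d$, so that $(X_N)$ is the jump chain. A vertex $x$ of load $j$ receives balls at rate $1/2d$ from each neighbour of load at least $j$, and at a further rate $1/2d$ from each neighbour of load at least $j+1$. We may construct the process by letting $x$ leave load $j$ when the integral of this rate reaches $\xi_x(j)$, where the $\xi_x(j)$ are independent exponential variables of mean~$1$.

Let $T_x(j)$ be the time at which $x$ reaches load $j$. We call $j$ the \emph{level}. For an edge $e=xy$, write $T_e=T_x\vee T_y$. Then $T(j+1)=\cF(T(j),\xi(j))$, where $S=\cF(T,\xi)$ is defined by
\begin{equation}\label{eq.rate}
\int_{-\infty}^{S_x}r_x(t)\,dt=\xi_x,\qquad
r_x(t)=\frac1{2d}\sum_{y\sim x}\I_{t\ge T_{xy}}\big(1+\I_{t\ge S_y}\big).
\end{equation}
For any $T\in\R^V$, these relations determine the $S_x$ one after another in increasing order, and $S_x>T_x$. We shall allow any initial vector $T(0)$. The allocation process has $T(0)=0$, and we call such a copy of the chain \emph{flat}.

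For a smooth function $\psi$,
\begin{multline}\label{eq.psi}
2d\int_{-\infty}^{S_x}\psi'(t)r_x(t)\,dt=\sum_{y\sim x}\big[\psi(S_x\vee T_y)-\psi(T_x\vee T_y)\\
+\psi(S_x\vee S_y)-\psi(T_x\vee S_y)\big].
\end{multline}
In particular,
\begin{equation}\label{eq.max}
\sum_{y\sim x}\big[(S_x\vee T_y)-(T_x\vee T_y)+(S_x\vee S_y)-(T_x\vee S_y)\big]=2d\xi_x.
\end{equation}

\begin{lemma}\label{lem.basic}
\textup{(i)} The vector $S=\cF(T,\xi)$ is a non-decreasing function of $(T_e)$ and $\xi$. Adding a constant to $T$ adds the same constant to $S$. Raising every $\xi_x$ by $s$ raises each $S_x$ by at most $2ds$.

\textup{(ii)} We have $\xi_x/2\le S_x-\min_{e\ni x}T_e\le2d\xi_x$.

\textup{(iii)} We have $\sum_e(S_e-T_e)=d\sum_x\xi_x$.

\textup{(iv)} Let $T$ be fixed, and let $\psi$ be a polynomial or $\psi(t)=\ee^{\theta t}$ with $|\theta|\le1/10d$. Then $\E\sum_e(\psi(S_e)-\psi(T_e))=d\E\sum_x\psi'(S_x)$.
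\end{lemma}

\begin{proof}
The rate $r_x$ vanishes before $t_x=\min_{e\ni x}T_e$ and lies in $[1/2d,2]$ afterwards. This gives (ii).

The assertion about constants in (i) is clear. For the rest, let $\widetilde T_e\le T_e$ and $\widetilde\xi_x\le\xi_x+s$ everywhere, with $s\ge0$. If $\widetilde S_x>S_x+2ds$ for some $x$, choose such an $x$ with $S_x$ least. Then $\widetilde r_x(t+2ds)\ge r_x(t)$ for $t<S_x$, and $\widetilde r_x\ge1/2d$ on $[t_x,t_x+2ds]$. So the integral of $\widetilde r_x$ up to $S_x+2ds$ is at least $\xi_x+s$, a contradiction.

When (\ref{eq.psi}) is summed over $x$, the first and last terms on the right cancel, leaving $2\sum_e(\psi(S_e)-\psi(T_e))$. This gives (iii). It also gives (iv), because $S_x$ has hazard rate $r_x$.
\end{proof}

Put $u_x(j)=T_x(j)-j$ and $m_e(j)=T_e(j)-j$. By (i), $(m(j))$ is a time-homogeneous Markov chain. Replacing $T(0)$ by $T(0)\vee\min_eT_e(0)$ changes neither $m(0)$ nor the later levels, so we always assume $\|u(0)\|\le\|m(0)\|$. By (ii),
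\begin{equation}\label{eq.um}
\|u(j)\|\le1+\big(\|m(j-1)\|\vee\|m(j)\|\big)\qquad(j\ge1).
\end{equation}

For a flat copy, define $\A(t)=\max_{j\le t}\|m(j)\|$. Such a copy has $\E m_e(j)=0$, by (iii) and symmetry. Hence $\E u_x(j)=-\frac12\E|u_x(j)-u_y(j)|$ for $x\sim y$. Now (iv), with $\psi(t)=(t-j)^2$, gives $\E m_e(j)^2-\E m_e(j-1)^2=1-\E|u_x(j)-u_y(j)|$. Thus, for a flat copy,
\begin{equation}\label{eq.grad}
\sum_{j\le t}\E|T_x(j)-T_y(j)|\le t\qquad(x\sim y).
\end{equation}

From now on $0<|\theta|\le1/10d$. Define
\[
\Phi(j)=\sum_e\ee^{\theta m_e(j)},\qquad \Upsilon(j)=\sum_{e=xy}\big|\ee^{\theta u_x(j)}-\ee^{\theta u_y(j)}\big|.
\]
Then $\theta d\sum_x\ee^{\theta u_x}=\theta\Phi-|\theta|\Upsilon/2$. By (iv), the conditional expectation of $(1-\theta)\Phi(j+1)+|\theta|\Upsilon(j+1)/2$ is $\ee^{-\theta}\Phi(j)$, and so
\begin{equation}\label{eq.drift}
\E\big[\Phi(j+1)+\tfrac14|\theta|\Upsilon(j+1)\mid T(0),\dots,T(j)\big]\le(1+\theta^2)\Phi(j).
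\end{equation}

Here is an informal outline of the proof. Inequality (\ref{eq.drift}) says that $\ee^{\theta u}$ is nearly constant on boxes of side $c/|\theta|$. Concentration controls averages over boxes of side $R$ for about $R^d$ levels. Together these give a polynomial bound on $\A(t)$. To do better, we couple the chain with a flat copy for $t$ levels. The noise cancels in the difference, which smooths out on boxes of side $R$ close to $\sqrt t$. A bound valid for $t$ levels therefore extends to almost $t^{d/2}$ levels, and for $d\ge3$ we can iterate. We lose only a constant factor in each of $O(\log\log n)$ rounds.

\section{Coupling}\label{S:couple}

Let $T$ and $T'$ be copies of the chain driven by the same variables $\xi_x(j)$, and put $\tau=T-T'$. By Lemma~\ref{lem.basic}(i), $\max_x\tau_x(j)$ does not increase with $j$, and $\min_x\tau_x(j)$ does not decrease.

Let $T^s=T'+s\tau$ for $s\in[0,1]$. For two vertex--level pairs $a$ and $b$, let $\mu_{ab}(s)=\tau_a$ if $T^s_a\ge T^s_b$, and $\mu_{ab}(s)=\tau_b$ otherwise. Then $\mu_{ab}=\mu_{ba}$ for all but at most one $s$, and
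\begin{equation}\label{eq.interp}
(T_a\vee T_b)-(T'_a\vee T'_b)=\int_0^1\mu_{ab}\,ds.
\end{equation}
At level $j$, we abbreviate $(x,j)$ to $x$ and $(x,j-1)$ to $x^-$. For a smooth convex function $\psi$, let $B(p,q)=\psi(p)-\psi(q)-\psi'(q)(p-q)\ge0$. For $e=xy$, define
\begin{gather*}
I_e(j)=\int_0^1\psi(\mu_{xy})\,ds,\qquad W_e(j)=\int_0^1|\psi(\mu_{xy^-})-\psi(\mu_{x^-y})|\,ds,\\
D_{x\to y}(j)=\int_0^1\big[B(\mu_{x^-y^-},\mu_{xy^-})+B(\mu_{x^-y},\mu_{xy})\big]\,ds,\qquad D_e=D_{x\to y}+D_{y\to x}.
\end{gather*}

\begin{lemma}\label{lem.energy}
For every $\phi:V\to[0,\infty)$,
\[
\sum_{e=xy}\big[(\phi_x+\phi_y)(I_e(j)-I_e(j-1))+(\phi_x\wedge\phi_y)D_e(j)\big]\le\sum_{e=xy}|\phi_x-\phi_y|W_e(j).
\]
This holds for any two arrays that increase with the level and satisfy \textup{(\ref{eq.max})}, with the same $\xi$, at each $x$ with $\phi_x>0$.
\end{lemma}

\begin{proof}
Subtract the two instances of (\ref{eq.max}) and use (\ref{eq.interp}) to get
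\[
\sum_{y\sim x}\ \sum_{b\in\{y^-,y\}}\int_0^1(\mu_{xb}-\mu_{x^-b})\,ds=0.
\]
Since $T^s_x>T^s_{x^-}$, either $\mu_{xb}=\tau_x$ or $\mu_{xb}=\mu_{x^-b}$. In both cases
\[
\psi'(\tau_x)(\mu_{xb}-\mu_{x^-b})=\psi(\mu_{xb})-\psi(\mu_{x^-b})+B(\mu_{x^-b},\mu_{xb}).
\]
Multiplying the first identity by $\psi'(\tau_x)$ therefore gives
\[
\sum_{y\sim x}\Big[I_{xy}(j)-I_{xy}(j-1)+D_{x\to y}(j)+\int_0^1\big(\psi(\mu_{xy^-})-\psi(\mu_{x^-y})\big)ds\Big]=0.
\]
The last integral is antisymmetric in $x$ and $y$. Multiply by $\phi_x$ and sum.
\end{proof}

The term $D_e$ need not control the difference of $\tau$ across $e$. It does so when one endpoint is the last in its neighbourhood to reach a level, with a margin. Fix $\varepsilon=1/50d$ and an integer $r\ge2$ with $0.99^{r-1}\le\varepsilon/3$. Let $K=K(d)$ be a large constant, chosen in the proof of Lemma~\ref{lem.many}. For $1\le k\le r+1$, call $(x,j)$ a \emph{$k$-hub} of $T$ if, for all $y\sim x$ and all $j-k<i\le j$,
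\begin{equation}\label{eq.hub}
T_x(i-1)+k\le T_y(i)\le T_x(i)-k,\qquad T_x(i)\le T_x(i-1)+K-k.
\end{equation}

Suppose that $(x,j)$ is a $1$-hub of $T'$. Let $y\sim x$ and $\Delta=|\tau_x(j)-\tau_y(j)|$. Since $T$ increases with the level, $\tau_{x^-}\le\tau_x+K$. So $T^s_{x^-}<T^s_y<T^s_x$ for $s<1/(K+\Delta)$. For these $s$ we have $\mu_{x^-y}=\tau_y$ and $\mu_{xy}=\tau_x$, whence
\begin{equation}\label{eq.hubD}
B(\tau_y(j),\tau_x(j))\le(K+\Delta)D_{xy}(j).
\end{equation}

Next we show that one copy inherits most hubs of the other. For a box $Q$ of side $\ell\le L/3$, let $3Q$ be the concentric box of side $3\ell$.

\begin{lemma}\label{lem.inherit}
Let $Q$ have side $\ell\ge2$. Let $T,T'$ be arrays on $3Q\times\{i,\dots,i+t\}$ that increase with the level and satisfy \textup{(\ref{eq.max})}, with the same $\xi$, wherever $\dist(x,Q)<\ell$. Suppose that $|\tau|\le a$ throughout, and let $1\le k\le r$. Then at most $Ca^2\ell^{d-2}(\ell^2+t)$ pairs $(x,j)$, with $x\in Q$ and $i+k<j\le i+t$, are $(k+1)$-hubs of $T'$ but not $k$-hubs of $T$.
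\end{lemma}

\begin{proof}
Take $\psi(p)=p^2$, so that $B(p,q)=(p-q)^2$ and $W_e\le a^2\wedge2a\sqrt{2D_e}$. Take $\phi_x=(1-\dist(x,Q)/\ell)_+^2$. Either $\phi_x\vee\phi_y\le\ell^{-2}$, or $|\phi_x-\phi_y|\le3\sqrt{\phi_x\wedge\phi_y}/\ell$. In both cases
\[
|\phi_x-\phi_y|W_e\le\tfrac12(\phi_x\wedge\phi_y)D_e+Ca^2\ell^{-2}.
\]
By Lemma~\ref{lem.energy}, the sum of $D_e(j)$ over all levels and all edges meeting $Q$ is at most $Ca^2\ell^{d-2}(\ell^2+t)$.

It remains to show that a $(k+1)$-hub $(x,j)$ of $T'$ is a $k$-hub of $T$ if $D_{xy}(l)\le c$ for all $y\sim x$ and $j-k\le l\le j$, with $c$ small. By (\ref{eq.hubD}), $|\tau_x(l)-\tau_y(l)|\le1/4$ for these $l$. For $l>j-k$, put $\Delta'=|\tau_y(l)-\tau_x(l-1)|$. When $s<1/(1+\Delta')$ we have $T^s_y(l-1)<T^s_x(l-1)<T^s_y(l)$. So $D_{y\to x}(l)\ge\Delta'^2/(1+\Delta')$, and $\Delta'\le1/4$. Each difference constrained in (\ref{eq.hub}) thus changes by at most $1/2$ between $T'$ and $T$.
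\end{proof}

\begin{lemma}\label{lem.many}
There is $c_0>0$ with the following property. Let $T$ be flat, let $C\le\ell\le L/3$ and $M,A\ge1$, and fix an interval of $M\ell^2$ levels in $(0,t]$. Outside an event of probability $n\ee^{-cM}$, if $\A(t)\le A$, then every box of side $\ell$ contains at most $CMA^2\ell^{d-2}$ vertices with fewer than $c_0\ell^2$ $r$-hubs in the interval.
\end{lemma}

\begin{proof}
Put $k=r+1$. Suppose that $|T_y-T_x|\le H$ for all $y\sim x$ at some level. With probability at least a constant depending on $d$ and $H$, the next variables satisfy
\[
\xi_y-2(H+k)\in[0,1]\quad(y\sim x),\qquad \xi_x-2(H'+k)\in[0,1],
\]
where $H'=H+2d(2H+2k+1)$. Lemma~\ref{lem.basic}(ii) then gives
\[
T_x+k\le S_y\le T_x+H'\le S_x-k,\qquad S_x\le T_x+H'',
\]
with $H''=H+2d(2H'+2k+1)$. In particular $|S_y-S_x|\le H''$. Starting from $H=8d$ and repeating this $k$ times, we obtain a $k$-hub at $x$ with probability at least $c$, provided $K$ is large enough. This fixes $K$.

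By (\ref{eq.grad}), the expected number of levels up to $\ell^2$ at which some $|T_y-T_x|$ exceeds $8d$ is at most $\ell^2/4$. So the number of $k$-hubs at $x$ up to level $\ell^2$ has mean at least $c\ell^2$. As it is at most $\ell^2$, it exceeds $2c_0\ell^2$ with probability at least $c$, for a suitable $c_0$.

Split the given interval into $M$ pieces of length $\ell^2$. At the initial level $i$ of each piece, start a new copy with $T'(i)\equiv i$, driven by the same $\xi$. These copies are independent on their pieces. Except with probability $n\ee^{-cM}$, every vertex has $2c_0\ell^2$ $k$-hubs in at least one of them. If $\A(t)\le A$, then $|\tau|\le A+1$ on each piece. Lemma~\ref{lem.inherit} shows that at most $CMA^2\ell^d$ of these hubs in a given box fail to be $r$-hubs of $T$. Each exceptional vertex accounts for at least $c_0\ell^2$ of them.
\end{proof}

\section{Concentration of measure for the allocation model}\label{S:model}

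Let $R\le L$. Let $F_z(j)$ be the average of $m_e(j)$ over the $dR^d$ edges that leave a vertex of $Q_R(z)$ in a positive coordinate direction. Raising one variable $\xi_x(i)$ by $s$ lowers no $m_e(j)$, and raises $\sum_em_e(j)$ by $ds$ for $j>i$. So it raises $F_z(j)$ by at most $sR^{-d}$. Raising all the variables of one level by $s$ raises $F_z(j)$ by at most $2ds$. These facts come from Lemma~\ref{lem.basic}, and Lemma~\ref{lem.conc} now gives
\begin{equation}\label{eq.conc}
\E\exp\big(4|\theta|\,|F_z(j)-\E F_z(j)|\big)\le C\qquad(\theta^2j\le R^d).
\end{equation}

We relate $\Phi$ to these averages through quantiles. For $g:V\to(0,\infty)$, let $q_\ell g(z)$ be the largest $q$ such that $g\ge q$ on at least nine tenths of $Q_\ell(z)$. Define
\[
f_j(x)=\min_{e\ni x}\ee^{\theta m_e(j)},\qquad\Psi_\ell(j)=\sum_zq_\ell f_j(z).
\]
Markov's inequality gives $\Psi_\ell\le2\Phi$.

Let $G\ge4$ and $t_*\ge1$ be parameters. We consider initial states with $\|m(0)\|\le G$, and let $\zeta$ be the first level at which $\|m\|>G$. For a non-negative function $Z$ of the state, write
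\[
\br Z=\sum_{j=0}^J\ee^{j/t_*}\E[Z(j);\,\zeta>j].
\]
Inequalities involving $\br\cdot$ are asserted for every $J\ge0$ and every such initial state.

\begin{lemma}\label{lem.close}
Let $\theta>0$ and $\Lambda\ge1$. Suppose that, for both $\theta$ and $-\theta$,
\begin{equation}\label{eq.smooth}
\br\Phi\le\Lambda\big(\br{\Psi_R}+\Phi(0)\big).
\end{equation}
Suppose either that the chain is flat, or that $R=L$ and $\sum_em_e(0)=0$. Then, for $1\le j\le R^d/\theta^2$,
\begin{equation}\label{eq.close}
\E\big[\ee^{\theta\|m(j)\|};\,\zeta\ge j\big]\le C\Lambda^2n^2\big(j+\ee^{\theta\|m(0)\|-j/t_*}\big).
\end{equation}
In particular, for $0\le a\le G$ and $1\le t\le R^d/\theta^2$,
\begin{equation}\label{eq.tail}
\P(\A(t)>a)\le C\Lambda^2n^2t^2\ee^{-\theta a}.
\end{equation}
\end{lemma}

\begin{proof}
In both cases $\E F_z(j)=0$. Let $\Theta$ be the sum of the potentials $\Phi$ for $\theta$ and $-\theta$, so that $\Theta\ge\ee^{\theta\|m\|}$. For either sign, if $q=q_Rf_j(z)\ge1$, then $\theta|F_z|\ge0.9\log q-0.1\,\theta\|m\|$. Hence, whatever the value of $q$,
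\[
q\le\ee^{2\theta|F_z|}\Theta^{1/2}\le\frac{\Theta}{4\Lambda n}+\Lambda n\,\ee^{4\theta|F_z|}.
\]
Sum over $z$ and the two signs, and use (\ref{eq.smooth}) and (\ref{eq.conc}). For $J\le R^d/\theta^2$ we obtain
\[
\br\Theta\le\tfrac12\br\Theta+C\Lambda^2n^2(J+1)\ee^{J/t_*}+\Lambda\Theta(0).
\]
Here $\br\Theta$ is finite. Take $J=j-1$, keep only the last term of $\br\Theta$, and apply (\ref{eq.drift}) for one more level. This gives (\ref{eq.close}). For (\ref{eq.tail}), note that $\zeta\ge j$ at the first level $j$ with $\|m(j)\|>a$.
\end{proof}

\section{Expectation of the potential}\label{S:pot}

The aim of this section is to prove (\ref{eq.smooth}) when $R$ is any fixed power of $G$. We start with some geometry. Let $U\subseteq V$ and $0<\rho\le1/2$. A box $Q$ of side $\ell$ is \emph{$(\rho,\sigma)$-good for $U$} if every $S\subseteq Q$ with density $|S|/|Q|\in[\rho,1-\rho]$ is joined to $Q\setminus S$ by at least $\sigma\ell^{d-1}$ edges with both ends in $U$. Put $\rho_0=2^{-d}/10$.

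\begin{lemma}\label{lem.geom}
\textup{(i)} A box of side $\ell$ with at most $\rho\ell^{d-1}/8d$ vertices outside $U$ is $(\rho,\rho/4)$-good for $U$.

\textup{(ii)} There is $c_\rho>0$ such that the following holds when $1/c_\rho\le\ell'\le c_\rho\ell$. If $S$ has density in $[\rho,1-\rho]$ in a box of side $\ell$, then it has density in $[\rho/4,1-\rho/4]$ in at least $c_\rho\ell^{d-1}\ell'$ sub-boxes of side $\ell'$. Consequently the box is $(\rho,c_\rho\sigma)$-good if all its sub-boxes of side $\ell'$ are $(\rho/4,\sigma)$-good.

\textup{(iii)} If $\ell/2\le\ell'\le\ell$ and $Q_\ell(z)$ is $(\rho_0,\sigma)$-good for $U$, then
\[
q_{\ell'}g(z)\le q_\ell g(z)+\sigma^{-1}\ell^{1-d}\sum_{xy\subseteq U\cap Q_\ell(z)}|g(x)-g(y)|.
\]
The last term, summed over $z$, is at most $\sigma^{-1}\ell\sum_{xy\subseteq U}|g(x)-g(y)|$.
\end{lemma}

\begin{proof}
(i) Join each ordered pair of vertices of the box by the path that corrects the coordinates in order. An edge lies on at most $\ell^{d+1}$ paths. So $S$ has at least $\rho\ell^{d-1}/2$ boundary edges in the box. At most $\rho\ell^{d-1}/4$ of them have an end outside $U$.

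(ii) Let $h(z)$ be the density of $S$ in the sub-box with corner $z$. It is defined on a box of side $\ell-\ell'+1$, changes by at most $1/\ell'$ along an edge, and has mean in $[3\rho/4,1-3\rho/4]$. We are done if $\mathcal B=\{\rho/4\le h\le1-\rho/4\}$ has density at least $\rho/4$. Otherwise $\{h<\rho/4\}$ and $\{h>1-\rho/4\}$ both have density at least $\rho/4$. By the proof of (i), each set $\{h>a\}$ with $1/3\le a\le2/3$ then has at least $\rho(\ell/2)^{d-1}/8$ boundary edges. These edges have their ends in $\mathcal B$, and each serves a set of values $a$ of measure at most $1/\ell'$. Integrating over $a$ proves the first assertion. The second follows because an edge lies in at most $\ell'^d$ sub-boxes.

(iii) For $q_\ell g(z)<a\le q_{\ell'}g(z)$, the set $\{g\ge a\}$ has density between $0.9\cdot2^{-d}$ and $0.9$ in $Q_\ell(z)$. Integrate the definition of goodness over $a$.
\end{proof}

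Call $\beta>0$ \emph{admissible} if there is $c_\beta>0$ such that
\[
\P(\A(t)>t^\beta)\le\exp(-t^{c_\beta})\quad\text{for all large $t$ and all }t^{0.4}\le L\le\exp(t^{c_\beta}).
\]

\begin{lemma}\label{lem.first}
There is $c_1\in(0,1)$ such that, if $t_*\ge\theta^{-2}$ and $\lambda\le L\wedge(c_1/|\theta|)$ is a power of two, then
\[
\br\Phi\le C\br{\Psi_\lambda}+C\theta^{-2}\Phi(0).
\]
Moreover, $0.21$ is admissible.
\end{lemma}

\begin{proof}
We have $\Phi\le2d\Psi_1+C\Upsilon$ and $\sum_{xy}|f_j(x)-f_j(y)|\le C\Upsilon(j)$. Apply Lemma~\ref{lem.geom}(i) and (iii) with $U=V$ at the sides $2,4,\dots,\lambda$. This gives $\Phi\le2d\Psi_\lambda+C\lambda\Upsilon$. Multiplying (\ref{eq.drift}) by $\ee^{(j+1)/t_*}\I_{\zeta>j}$ and summing gives
\[
\sum_{j=1}^J\ee^{j/t_*}\E[\Upsilon(j);\,\zeta>j]\le C|\theta|\br\Phi+4\Phi(0)/|\theta|.
\]
The first assertion follows if $c_1$ is small.

For the second, take $G=t^{0.21}$, $\theta=t^{-0.205}$, and $R$ the largest permitted $\lambda$. Then $\theta^2t\le R^3$ for large $t$, and (\ref{eq.tail}) gives $\P(\A(t)>G)\le Cn^2t^3\exp(-t^{0.005})$.
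\end{proof}

To reach larger boxes, we couple $T$ with a flat copy $T'$. In what follows, $u'$ and $\A(t)$ refer to $T'$. Given $w$, divide the positive levels into consecutive \emph{windows} of length $w$. Let $U_j$ be the set of vertices at which $T'$ has a $1$-hub in the window containing $j$.

\begin{lemma}\label{lem.compare}
Let $|\theta|\ge1/G$, and let $t\ge G^2$ be a multiple of $w$. For $1\le j\le t$, put $\kappa_j=\ee^{3|\theta|\|u'(j)\|}$. There are random functions $g_j:V\to(0,\infty)$ such that:

\textup{(i)} $\kappa_j^{-1}f_j\le g_j\le\kappa_jf_j$ and $\Phi(j)\le2\kappa_j\Phi(0)$;

\textup{(ii)} if $\ell\le\sqrt t$, then $q_\ell g_j(z)\le C\ell^{-d}\sum_e\ee^{-\dist(e,z)/\sqrt t}\,\ee^{\theta m_e(0)}$;

\textup{(iii)} $\sum_{j=1}^t\sum_{xy\subseteq U_j}|g_j(x)-g_j(y)|\le Cw\sqrt t\,\Phi(0)$.
\end{lemma}

\begin{proof}
Take $\psi(p)=\ee^{\theta p}$ in Section~\ref{S:couple}. We have $|\tau|\le G$ and $I_e(0)=\ee^{\theta m_e(0)}$. For $e=xy$, put $\gamma_e(j)=2\int_{1/2}^1\psi(\mu_{xy})\,ds$, and let $g_j(x)=\min_{e\ni x}\gamma_e(j)$. Lemma~\ref{lem.energy} with $\phi\equiv1$ gives
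\begin{equation}\label{eq.budget}
\sum_e\gamma_e(j)\le2\Phi(0),\qquad\sum_{j\ge1}\sum_eD_e(j)\le2\Phi(0).
\end{equation}
If $s\ge1/2$ and $T^s_x\ge T^s_y$, then $u_x\ge u_y-2\|u'\|$. Hence $|\mu_{xy}(s)-m_e|\le3\|u'\|$ for $s\ge1/2$, and (i) follows.

The inequality $(v-1)^2\le2(v\vee1)(v-1-\log v)$, for $v>0$, gives
\begin{equation}\label{eq.breg}
(\psi(p)-\psi(q))^2\le2(\psi(p)\vee\psi(q))B(p,q).
\end{equation}
With $\alpha=2/\sqrt t\le1/2$, it follows that
\begin{equation}\label{eq.young}
|\psi(p)-\psi(q)|\le2\alpha(\psi(p)\wedge\psi(q))+B(p,q)/\alpha.
\end{equation}
In particular $W_e(j)\le4\alpha I_e(j-1)+D_e(j)/\alpha$. The weight $\phi_x=\ee^{-\dist(x,z)/\sqrt t}$ satisfies $|\phi_x-\phi_y|\le\alpha(\phi_x\wedge\phi_y)$. By Lemma~\ref{lem.energy}, the sum $\sum_e(\phi_x+\phi_y)I_e(j)$ grows by a factor at most $1+8/t$ per level. With Markov's inequality, this proves (ii).

Two applications of (\ref{eq.young}) give
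\begin{equation}\label{eq.vert}
|\gamma_e(j)-\gamma_e(j-1)|\le2\alpha(\gamma_e(j)+\gamma_e(j-1))+2D_e(j)/\alpha.
\end{equation}
If $(x,j)$ is a $1$-hub of $T'$ and $e=xy$, we claim that
\begin{equation}\label{eq.horiz}
|\gamma_e(j)-\psi(\tau_x(j))|\le|\psi(\tau_y(j))-\psi(\tau_x(j))|\le2\alpha\gamma_e(j)+CD_e(j)/\alpha.
\end{equation}
The first inequality is clear. Let $\Delta=|\tau_x(j)-\tau_y(j)|\le2G$. If $\Delta\le1$, the second follows from (\ref{eq.young}) and (\ref{eq.hubD}). If $\Delta>1$, then (\ref{eq.breg}) and (\ref{eq.hubD}) bound the middle term by
\[
\frac{2(K+\Delta)D_e(j)}{1-\ee^{-|\theta|\Delta}}\le CGD_e(j)\le CD_e(j)/\alpha.
\]
By (\ref{eq.vert}) and (\ref{eq.horiz}), if $x\in U_j$, then the numbers $\gamma_e(j)$ with $e\ni x$ differ by at most
\[
\delta_x(j)=C\sum_i\sum_{e\ni x}\big(\alpha\gamma_e(i)+D_e(i)/\alpha\big),
\]
where $i$ runs over the window containing $j$. Thus $|g_j(x)-g_j(y)|\le\delta_x(j)+\delta_y(j)$ for $xy\subseteq U_j$, and (iii) follows from (\ref{eq.budget}).
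\end{proof}

By (\ref{eq.um}), $\|u'(j)\|\le\A(t)+1$ for $j\le t$. If $j<\zeta$, then also $\|u'(j)\|\le\|u(j)\|+G\le2G+1$. So, in the setting of the lemma,
\begin{equation}\label{eq.crude}
\Psi_\ell(j)\le C\ee^{6|\theta|(\A(t)\wedge G)}\Phi(0)\qquad(j<t\wedge\zeta).
\end{equation}
The next lemma lets us restart the flat copy at every level.

\begin{lemma}\label{lem.restart}
Let $Z$ be a non-negative function of $m$, and let $t\le t_*$. If $\E\sum_{j<t\wedge\zeta}Z(j)\le\nu t\Phi(0)$ whenever $\|m(0)\|\le G$, then $\br Z\le\ee\nu(\br\Phi+t\Phi(0))$.
\end{lemma}

\begin{proof}
Each $j\in[0,J]$ lies in exactly $t$ of the intervals $[i,i+t)$ with $-t<i\le J$. On each interval, apply the hypothesis from level $i\vee0$, using the Markov property. The weight $\ee^{j/t_*}$ varies by a factor at most $\ee$ on the interval.
\end{proof}

For short windows, Lemma~\ref{lem.many} does not by itself show that $U_j$ is well connected. That requires a multi-scale argument, which we give in the appendix.

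\begin{lemma}\label{lem.perc}
There are $\sigma,c_2>0$ such that the following holds when $\ell$ is a large power of two and $3\ell\le L\le\exp(\ell^{c_2})$. Let $t$ be the least power of two with $t\ge\ell^{2+4\varepsilon}$. There is a window length $w\le\ell^\varepsilon$, dividing $t$, such that for every $z$,
\[
\frac1t\sum_{j=1}^t\P\big(Q_\ell(z)\text{ is not $(\rho_0,\sigma)$-good for }U_j\big)\le\ell^{-0.05}.
\]
\end{lemma}

\begin{lemma}\label{lem.local}
Let $\beta\le0.21$ be admissible. There is $\delta\in(0,0.01)$ such that the following holds for large $G$. Let $G^{-1}\le|\theta|\le G^{\delta-1}$, let $\lambda\in[G,G^{0.45/\beta}]$ be a power of two, and let $3\lambda\le L\le\exp(G^\delta)$ and $t_*\ge\lambda^3$. Then
\begin{equation}\label{eq.local}
\br\Phi\le C\br{\Psi_\lambda}+\lambda^3\Phi(0).
\end{equation}
Furthermore, every $\beta>0$ is admissible.
\end{lemma}

\begin{proof}
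Let $\lambda_0$ be the largest power of two not exceeding $c_1/|\theta|$. Fix a power of two $\ell\in(\lambda_0,\lambda]$, and take $t$ and $w$ from Lemma~\ref{lem.perc}. If $\delta$ is small, that lemma applies, $G^2\le t\le\ell^{2.1}$, and $\P(\A(t)>t^\beta)\le\exp(-G^{2\delta})$. Put
\[
\kappa=\ee^{3|\theta|(t^\beta+1)},\qquad Z=(\Psi_{\ell/2}-\kappa^2\Psi_\ell)_+.
\]
Since $t^\beta\le G^{0.945}$, we have $\kappa\le1+G^{-0.04}$.

We bound $\E\sum_{j<t\wedge\zeta}Z(j)$. By (\ref{eq.crude}), level $0$ and the event $\A(t)>t^\beta$ together contribute at most $C\Phi(0)$. Otherwise, Lemma~\ref{lem.compare}(i) gives
\[
Z(j)\le\kappa\sum_z\big(q_{\ell/2}g_j(z)-q_\ell g_j(z)\big)_+.
\]
The pairs $(z,j)$ for which $Q_\ell(z)$ is good for $U_j$ contribute at most $C\ell w\sqrt t\,\Phi(0)$, by Lemmas~\ref{lem.geom}(iii) and~\ref{lem.compare}(iii). For the other pairs we use Lemma~\ref{lem.compare}(ii), whose right side is deterministic. By Lemma~\ref{lem.perc}, their expected contribution is at most $Ct\ell^{-0.05}(\sqrt t/\ell)^d\Phi(0)$. As $2d\varepsilon=0.04$, both amounts are at most $C\ell^{-\varepsilon}t\Phi(0)$. Lemma~\ref{lem.restart} gives
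\[
\br{\Psi_{\ell/2}}\le\kappa^2\br{\Psi_\ell}+C\ell^{-\varepsilon}\big(\br\Phi+\ell^{2.1}\Phi(0)\big).
\]
Combine these $O(\log G)$ inequalities with Lemma~\ref{lem.first} at side $\lambda_0$. The product of the factors $\kappa^2$ tends to $1$, and the total coefficient of $\br\Phi$ on the right tends to $0$. This proves (\ref{eq.local}).

Now let $t$ be large. Take $G=t^{0.8\beta}$, $\theta=G^{\delta-1}$, and $\lambda$ the least power of two with $\lambda^3\ge t$. Then $G\le\lambda\le t^{0.36}=G^{0.45/\beta}$. For $t^{0.4}\le L\le\exp(G^\delta)$, inequalities (\ref{eq.local}) and (\ref{eq.tail}) give $\P(\A(t)>G)\le Cn^2t^4\exp(-G^\delta)$. So $0.8\beta$ is admissible. Starting from $0.21$ and iterating completes the proof.
\end{proof}

\section{Proofs of Theorem~\ref{thm.main} and Theorem~\ref{thm.lattice}}\label{S:proofs}

Fix $\beta=0.45/52$ and the corresponding $\delta$ from Lemma~\ref{lem.local}. Let $G$ be large, and put $b=10d+14$. For an integer $R\ge G^{60}$ and $0<\eta\le1$, let $\cH(R,\eta)$ be the statement that, on every torus of side $L\ge R$, a flat copy satisfies
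\begin{equation}\label{eq.H}
\P\Big(\max_{j\le R^{5/2}}|m_e(j)|>a\Big)\le R^b\ee^{-\eta a}\qquad\text{for all edges $e$ and }0\le a\le G.
\end{equation}

To verify $\cH(R,\eta)$, it suffices to prove (\ref{eq.H}) for $R\le L\le R^4$, with $R^{b-1}$ in place of $R^b$. Indeed, construct the process from Poisson arrivals and coins on the edges. Up to time $s$, the loads at the ends of $e$ are determined by the arrivals and coins within distance $k$, unless some path of $k$ edges ending at $e$ receives arrivals in order. That has probability at most
\begin{equation}\label{eq.cone}
2(2d)^k(s/d)^k/k!.
\end{equation}
The event in (\ref{eq.H}) depends only on these loads up to time $s=R^{5/2}+G$. Taking $k=\lfloor R^4/4\rfloor$, we see that its probabilities on any two tori of side at least $R^4$ differ by at most $\ee^{-G}$.

\begin{lemma}\label{lem.step}
Suppose that $G^{60}\le R\le\exp(G^{\delta/4})$, that $G^{\delta/2-1}\le\eta\le G^{\delta-1}$, and that $\cH(R,\eta)$ holds. Let $|\theta|=\eta/200b$, $t_*=R^{5/2}$ and $R\le L\le R^5$. Then \textup{(\ref{eq.smooth})} holds with $\Lambda=R^3$. Consequently $\cH(R',\eta/200b)$ holds for $R\le R'\le R^{6/5}$.
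\end{lemma}

\begin{proof}
Let $\ell=\lceil G^{2.9}\rceil$, $M=\lceil\sqrt G\rceil$ and $w=M\ell^2\le R^{0.12}$. Let $t$ be the largest multiple of $w$ not exceeding $t_*$, and let $\lambda$ be the least power of two with $\lambda\ge G^3$. Put $\Pi=R^{2b}$. A union bound in (\ref{eq.H}) gives $\P(\A(t)>a)\le\Pi\ee^{-\eta a}$ for $0\le a\le G$. Since $24|\theta|\le\eta$, it follows that
\begin{equation}\label{eq.mom}
\E\ee^{12|\theta|(\A(t)\wedge G)}\le2\Pi.
\end{equation}
Set $A=4\eta^{-1}\log\Pi\le G$ and $\kappa=\ee^{3|\theta|(A+1)}\le2R^{0.12}$. Let $Z=(\Psi_\lambda-\kappa^2\Psi_R)_+$.

Let $\mathcal G$ be the event that $\A(t)\le A$ and that the conclusion of Lemma~\ref{lem.many} holds for the flat copy in every window up to level $t$. Then
\[
\P(\overline{\mathcal G})\le\Pi^{-3}+tn\ee^{-cM}\le2\Pi^{-3}.
\]
By (\ref{eq.crude}), (\ref{eq.mom}) and the Cauchy--Schwarz inequality, $\overline{\mathcal G}$ contributes at most $C\Phi(0)$ to $\E\sum_{j<t\wedge\zeta}Z(j)$. So does level $0$.

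On $\mathcal G$, each box of side $\ell$ has at most $CG^{-0.4}\ell^{d-1}$ vertices outside $U_j$. By Lemma~\ref{lem.geom}(i) and (ii), all boxes with side between $\lambda$ and $R$ are $(\rho_0,c)$-good for $U_j$. Apply Lemma~\ref{lem.geom}(iii) to $g_j$ along the sides $\lambda,2\lambda,4\lambda,\dots,R$, where the last ratio may be less than $2$. Lemma~\ref{lem.compare} gives, on $\mathcal G$,
\[
\sum_{j=1}^tZ(j)\le C\kappa Rw\sqrt t\,\Phi(0)\le CR^{-0.01}t\Phi(0).
\]
Hence, by Lemma~\ref{lem.restart},
\[
\br{\Psi_\lambda}\le\kappa^2\br{\Psi_R}+CR^{-0.01}\big(\br\Phi+t\Phi(0)\big).
\]
Together with (\ref{eq.local}), this proves (\ref{eq.smooth}) with $\Lambda=R^3$.

Now (\ref{eq.tail}) gives $\P(\A(R^3)>a)\le CR^{10d+12}\ee^{-|\theta|a}$ for $a\le G$. Since $R'^{5/2}\le R^3$ and $R'^4\le R^5$, the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Let the given torus have large side $L_0$ and $n_0$ vertices. Put $G=(\log n_0)^{C_0}$, where $C_0=C_0(d)$ is large. In particular, $G^{\delta/4}\ge\log^2n_0$.

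Let $R_0=\lceil G^{60}\rceil$. On tori with $R_0\le L\le R_0^4$, apply (\ref{eq.local}) and (\ref{eq.tail}) with $\theta=G^{\delta-1}$ and with $\lambda$ the least power of two above $G^{51}$. Since $R_0^{5/2}\le\lambda^3\le R_0^3$, this proves $\cH(R_0,G^{\delta-1})$.

We pass repeatedly from $R$ to $\lfloor R^{6/5}\rfloor\wedge L_0$ by Lemma~\ref{lem.step}. We reach $L_0$ in at most $C\log\log n_0$ steps, so $\eta$ falls by a total factor of at most $(\log n_0)^C$, where $C$ does not depend on $C_0$. If $C_0$ is large, $\eta$ stays above $G^{\delta/2-1}$ throughout.

From now on $L=L_0$. One more application of Lemma~\ref{lem.step} gives (\ref{eq.smooth}) with $R=L$, $\Lambda=L^3$ and $t_*=L^{5/2}$, for $\pm\theta$, where $cG^{\delta/2}\le\theta G\le G^\delta$.

Let $O(j)=\max_em_e(j)-\min_em_e(j)$, $J=L^3$ and $p=\exp(-G^{\delta/3})$. Suppose that $O(0)\le G/2$. After adding a constant, we may assume that $\sum_em_e(0)=0$, and so $\|m(0)\|\le G/2$. Since $J/t_*\ge\theta G$, inequality (\ref{eq.close}) gives
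\[
\P(\zeta\le J)\le L^C\ee^{-\theta G/2},\qquad\P(\|m(J)\|>G/8,\ \zeta>J)\le L^C\ee^{-\theta G/8}.
\]
Thus, with probability at least $1-p$,
\begin{equation}\label{eq.contract}
\max_{j\le J}O(j)\le2G\quad\text{and}\quad O(J)\le G/4.
\end{equation}

We now follow the flat copy for all levels. Let $Y_k=(O(kJ)-G/2)_+$. At level $kJ$, start a coupled copy from $\widetilde T=T\wedge(\min_eT_e+G/2)$. Then $\widetilde T\le T\le\widetilde T+Y_k$ at all later levels, and (\ref{eq.contract}) applies to $\widetilde T$. So, given the past, $Y_{k+1}\le(Y_k-G/4)_+$ with probability at least $1-p$. In any case, Lemma~\ref{lem.basic}(ii) gives $Y_{k+1}\le Y_k+2d\Sigma$, where $\Sigma$ is the sum of the $nJ$ variables $\xi$ used in these levels.

For $\omega=1/8dnJ$ we have $\E\ee^{4d\omega\Sigma}\le2$. By the Cauchy--Schwarz inequality, $y_k=\E\ee^{\omega Y_k}-1$ satisfies
\begin{equation}\label{eq.rec}
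y_{k+1}\le\big(\ee^{-\omega}+\sqrt{2p}\big)y_k+\sqrt{2p}.
\end{equation}
As $y_0=0$, we get $y_k\le C\sqrt p/\omega$ and $\P(Y_k>1)\le C\sqrt p/\omega^2$. With (\ref{eq.contract}), this shows that $\P(O(i)>3G)\le p^{1/3}$ for every level $i$.

Finally, let $h=\lceil12G\rceil$. By Lemma~\ref{lem.basic}(ii),
\[
T_x(i+h+1)\ge\min_eT_e(i)+\tfrac12\sum_{l=1}^h\xi_x(i+l).
\]
The sum is at least $h/2$ for every $x$, except with probability $n\ee^{-cG}$. So, except with probability $p^{1/3}+n\ee^{-cG}$, no vertex reaches load $i+h+1$ before all vertices have reached load $i$.

Let $j=\lfloor N/n\rfloor$. Some entry of $X_N$ is at most $j$, and some entry is at least $j$. Take $i=j+1$, and also $i=j-h-1$ if this is positive. We find that $\Gap(X_N)\le2h+2\le25G$, except with probability $2p^{1/3}+2n\ee^{-cG}\le\ee^{-\log^2n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.lattice}]
By (\ref{eq.cone}), we may replace $\Z^d$ by the torus of side $\lceil t^2\rceil$, at a cost of at most $\ee^{-t}$ in probability. The number of arrivals there by time $t$ is Poisson with mean $nt$, and is independent of the jump chain. So the average load is within $1$ of $t$, except with probability $2\ee^{-n/3t}$. Now apply Theorem~\ref{thm.main}, noting that $2d\log t\le\log n\le3d\log t$.
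\end{proof}

\section{Initial conditions}\label{S:init}

The empty initial state matters only for a finite time. Start from any load vector, with maximum $j_0$. From level $j_0$ onwards the passage times obey (\ref{eq.rate}), and $T(j_0)$ is finite and independent of the variables $\xi(j)$ with $j\ge j_0$. Conditional on $T(j_0)$, recursion (\ref{eq.rec}) holds with a finite $y_0$, whose contribution decays geometrically. The rest of the proof is unchanged, with $j$ the integer part of the average load. Hence, from any initial state,
\[
\limsup_{N\to\infty}\P\big(\Gap(X_N)>(\log n)^{C_d}\big)\le\ee^{-\log^2n}.
\]

\section{Extensions}\label{S:ext}

It remains to find the best value of $C_d$. Peres's suggestion would give a gap of order at most $(\log n)^{3/2}$ for $d\ge3$. Our proof loses a constant factor at each use of Lemma~\ref{lem.step}, and it also needs the small power $G^\delta$ to dominate $\log n$.

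Our argument does not cover $d=2$. In that case the number of levels $R^d$ allowed by (\ref{eq.conc}) is of the same order as the time needed to smooth a box of side $R$. In addition, the exponent from Lemma~\ref{lem.first} would be just too large for the appendix.

The energy inequality of Lemma~\ref{lem.energy} uses no symmetry of the graph. Edge-transitivity enters through the identity $\E m_e(j)=0$ and through (\ref{eq.grad}). On less symmetric graphs, one would also have to control the mean profile.

\appendix

\section{Proof of Lemma~\ref{lem.perc}}

For $1\le k\le r$, let $\ell_k$ be the least power of two with $\ell_k\ge\ell^{0.99^{k-1}}$, so that $\ell_1=\ell$. Let $M$ be the least power of two with $M\ge\ell_r^{0.001}$. Put $t_1=t$ and $t_k=M\ell_k^2$ for $k\ge2$, and let $w=t_r$. For large $\ell$ we have $w\le\ell^\varepsilon$ and $t_k\le\ell_k^{2.1}$, and $t_{k+1}$ divides $t_k$.

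Let $A_k=\ell_k^{0.441}$. We choose $c_2$ so small that $n\ee^{-cM}\le\exp(-\ell^c)$ and, by Lemma~\ref{lem.first},
\begin{equation}\label{eq.amp}
\P(\A(t_k)>A_k)\le\exp(-\ell^c)\qquad\text{whenever }3\ell_k\le L\le\exp(\ell^{c_2}).
\end{equation}

Put $\nu=c_0\ell_r^2/r$ and $\rho_k=4^{1-k}\rho_0$ for $k\ge1$. Call a vertex \emph{$k$-fast} in a window if it has at least $k\nu$ $k$-hubs there. We prove the following claim by downward induction on $k$, with constants $\sigma_k>0$ depending only on $d$. The case $k=1$ implies the lemma.

\smallskip
\emph{Claim. Consider a flat copy on a torus with $3\ell_k\le L\le\exp(\ell^{c_2})$, and a box $Q$ of side $\ell_k$. The expected fraction of windows in $(0,t_k]$ in which $Q$ is not $(\rho_k,\sigma_k)$-good for the set of $k$-fast vertices is at most $\ell_k^{-0.05}$.}
\smallskip

For $k=r$ there is one window. By Lemma~\ref{lem.many} and (\ref{eq.amp}), except with probability $2\exp(-\ell^c)$, at most $CMA_r^2\ell_r^{d-2}=o(\ell_r^{d-1})$ vertices of $Q$ fail to be $r$-fast. The claim follows from Lemma~\ref{lem.geom}(i).

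Now let $k<r$, and write $\lambda=\ell_k$ and $\lambda'=\ell_{k+1}$. Then $\lambda'$ is within a constant factor of $\lambda^{0.99}$. Let $T$ be the flat copy in the claim. Extend the independent variables $\xi_x(j)$ to negative $j$.

For each sub-box $Q'\subseteq Q$ of side $\lambda'$, define an auxiliary chain as follows. Regard $3Q'$ as a torus of side $3\lambda'$, and drive the chain on it by the variables $\xi_x(j)$ with $x\in3Q'$. Reset it to the constant vector $j$ at every level $j$ congruent to $\chi_{Q'}$ modulo $t_{k+1}$. Here $\chi_{Q'}$ is a uniformly random multiple of $w$ modulo $t_{k+1}$, chosen independently for each $Q'$. We call the stretch between consecutive resets a \emph{run}, and define hubs within each run.

Call $Q'$ \emph{bad} in a window if it is not $(\rho_{k+1},\sigma_{k+1})$-good for the $(k+1)$-fast vertices of its auxiliary chain. A given window occupies a uniformly random position in its run. By induction, $Q'$ is bad in that window with probability at most $\pi=\lambda'^{-0.05}$. Boxes with disjoint sets $3Q'$ are bad independently. So the number of bad sub-boxes has mean at most $\pi\lambda^d=o(\lambda^{d-1}\lambda')$ and variance at most $C\pi\lambda^d\lambda'^d$.

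Let $c_*=c_{\rho_k}$, from Lemma~\ref{lem.geom}(ii). By Chebyshev's inequality, the probability of more than $\frac12c_*\lambda^{d-1}\lambda'$ bad sub-boxes in the window is at most
\begin{equation}\label{eq.cheb}
C\pi(\lambda'/\lambda)^{d-2}\le C\lambda^{-0.059}.
\end{equation}

Call a pair $(Q',x)$ with $x\in Q'$ \emph{lost} in a window if $x$ is $(k+1)$-fast for the auxiliary chain of $Q'$, but not $k$-fast for $T$. By (\ref{eq.amp}) and (\ref{eq.um}), except with probability $\exp(-\ell^c)$, every auxiliary run stays within $2A_k+2$ of $T$ at all levels in $[0,t_k]$. Assume that this is so.

Apply Lemma~\ref{lem.inherit} to the part of each run that lies in $[0,t_k]$. For each $Q'$, at most $CA_k^2\lambda'^{d-2}t_k$ auxiliary $(k+1)$-hubs in $Q'\times(0,t_k]$ fail to be $k$-hubs of $T$. This bound absorbs the at most $k\lambda'^d$ hubs at levels $j\le k$. A lost pair accounts for at least $\nu\ge cw/M$ such hubs in its window. Hence the number of lost pairs, averaged over the windows, is at most $CMA_k^2\lambda'^{d-2}\lambda^d$. The fraction of windows with more than $c_*\sigma_{k+1}\lambda^{d-1}\lambda'^d/8d$ lost pairs is therefore at most
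\begin{equation}\label{eq.lost}
CMA_k^2\lambda/\lambda'^2\le C\lambda^{-0.09}.
\end{equation}

Consider a window in which neither the bad sub-boxes nor the lost pairs exceed these thresholds. Let $S\subseteq Q$ have density in $[\rho_k,1-\rho_k]$. By Lemma~\ref{lem.geom}(ii), $S$ has density in $[\rho_{k+1},1-\rho_{k+1}]$ in at least $\frac12c_*\lambda^{d-1}\lambda'$ sub-boxes that are not bad. Each of them contains at least $\sigma_{k+1}\lambda'^{d-1}$ boundary edges of $S$ whose ends are $(k+1)$-fast for its auxiliary chain.

A lost pair affects at most $2d$ of these box--edge pairs. So at least $\frac14c_*\sigma_{k+1}\lambda^{d-1}\lambda'^d$ of them involve an edge whose ends are both $k$-fast for $T$. Each edge lies in at most $\lambda'^d$ sub-boxes, so $Q$ is $(\rho_k,\sigma_k)$-good with $\sigma_k=c_*\sigma_{k+1}/4$.

By (\ref{eq.cheb}) and (\ref{eq.lost}), the expected fraction of other windows is at most $C\lambda^{-0.059}\le\lambda^{-0.05}$ for large $\ell$. This completes the induction. \qed

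\end{document}
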